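\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cEnd}{\mathcal{E}\!\mathit{nd}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
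\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The Hodge conjecture for K\"ahler manifolds]{The Hodge conjecture for K\"ahler manifolds:\\ threefolds and the diagonal of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold. The Chern classes of coherent sheaves on $X$ are Hodge classes. Voisin showed, with a torus of dimension four, that they need not generate all Hodge classes. We settle the degree that her example leaves open, that of curve classes: generation fails already on a simply connected threefold. For a family of fibre products we compute the number of missing classes, which is a Mordell--Weil rank. These threefolds also give a negative answer to a question of Lin on $1$-cycles. On threefolds of Kodaira dimension at most zero no class is missing. Finally we show that the K\"unneth standard conjecture, formulated with coherent sheaves, is false for compact K\"ahler surfaces.
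\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a compact K\"ahler manifold of dimension $n$. When $X$ is projective, the Hodge conjecture predicts that its rational Hodge classes are combinations of classes of subvarieties. When $X$ is not projective there may be too few subvarieties, even in degree $2$, as Zucker observed~\cite{Zu}. Coherent sheaves are a larger source of Hodge classes. Call a class \emph{analytic} if it is a rational polynomial in Chern classes of coherent sheaves on $X$. On a projective manifold the analytic classes are the algebraic ones. The natural K\"ahler form of the Hodge conjecture therefore asks whether every Hodge class is analytic.

The answer is yes in the degrees $0$, $2$ and $2n$, and so for all curves and surfaces. Voisin showed that in general it is no: she found a torus of dimension $4$ with a Hodge class of degree $4$ that is not analytic~\cite{Vo}. Products with projective spaces then give counterexamples in every degree $2p$ with $2\le p\le n-2$. One degree remains, namely $2n-2$, and it is the only one in question on a threefold. This degree is special. For projective manifolds the conjecture is a theorem there, by the hard Lefschetz theorem, and tori give no counterexample (Lemma~\ref{lem:tori}).

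A related question was raised by Lin in his work on the dual K\"ahler cone~\cite[\S1.4]{Lin}. Suppose that a Hodge class of degree $4$ on a compact K\"ahler threefold vanishes outside a surface $Y$. Is it the image of a Hodge class on a desingularization of $Y$? Lin proved that it is when $Y$ is irreducible. He also showed that a positive answer in general would solve the Oguiso--Peternell problem for threefolds.

We show that both questions have a negative answer. Our threefolds are fibre products $X=S\times_BR$ of two surfaces over a curve, as in the work of Schoen~\cite{Sch}, but with $S$ non-algebraic. We determine all their Hodge classes and all their analytic classes (Theorem~\ref{thm:rank}). For projective $R$ the difference of the two dimensions is the Mordell--Weil rank of $R$ over $B$. With a K3 surface and a rational elliptic surface we get a simply connected threefold on which the Hodge classes of degree $4$ have dimension $10$ and the analytic ones have dimension $2$.

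The mechanism is the following. A divisor class on $R$ of degree zero on the fibres lifts to a Hodge class of degree $4$ on $X$. On the other hand, as in Voisin's proof, an induction on the rank reduces the study of Chern classes to sheaves that are stable for every K\"ahler class. By Bogomolov's inequality, the discriminant of such a sheaf projects to a pseudoeffective class on $R$. Since the discriminant is rational and $S$ is not algebraic, this class has degree zero on the fibres. It is then a combination of components of fibres, and the Mordell--Weil classes are never reached.

Our examples have Kodaira dimension $1$ or $2$. This cannot be avoided: on a threefold of Kodaira dimension at most zero every Hodge class is analytic (Theorem~\ref{thm:kappa}).

The last result concerns the K\"unneth components of the diagonal. They are Hodge classes on $X\times X$ for every compact K\"ahler manifold $X$. One of Grothendieck's standard conjectures says that they are algebraic when $X$ is projective, and this is known for surfaces~\cite{Kl}. We exhibit K\"ahler surfaces for which they are not analytic (Theorem~\ref{thm:kunneth}). Here the proof is of a different kind. It reduces all sheaves to line bundles by base change. This is a form of the spectral cover construction; see~\cite{FMW}, and~\cite{BHT} for non-algebraic principal bundles.

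Section~\ref{sec:setting} states the results. Section~\ref{sec:analytic} collects what we need about analytic classes, and Sections~\ref{sec:rank}--\ref{sec:diagonal} prove the three theorems. Consequences and examples follow in Sections~\ref{sec:consequences} and~\ref{sec:examples}.

\section{Setting and statements}\label{sec:setting}

\subsection{Analytic classes}
Manifolds are connected, and cohomology has rational coefficients unless others are indicated. For a compact K\"ahler manifold $X$ put
\[
  \Hdg^{2p}(X)=H^{2p}(X,\Q)\cap H^{p,p}(X),\qquad \NS(X)=\Hdg^{2}(X).
\]
By the Lefschetz theorem on $(1,1)$-classes, $\NS(X)$ is spanned by first Chern classes of line bundles. A coherent sheaf on $X$ has Chern classes in $H^*(X)$, defined by real analytic resolutions~\cite{AH}. They generate a graded subalgebra $\An^*(X)$, whose elements are the \emph{analytic classes}. It consists of Hodge classes and contains the classes of all subvarieties. For a threefold we define the \emph{defect}
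\[
  \delta(X)=\dim\Hdg^4(X)-\dim\An^4(X).
\]
Thus $\delta(X)=0$ exactly when all Hodge classes on $X$ are analytic. We write $a(X)$ for the algebraic dimension and $\kappa(X)$ for the Kodaira dimension.

\subsection{Fibre products}\label{subsec:fibre}
A \emph{fibration} is a surjective holomorphic map with connected fibres. Let $g\colon R\to B$ be a fibration of a compact K\"ahler surface over a smooth curve. We write $f$ for the class of a fibre, and we use the same letter on every manifold fibred over $B$. Let $V(R)\subseteq\NS(R)$ be the span of the components of fibres, and put
\[
  \NS(R)^0=\{y\in\NS(R):\ y\cdot f=0\},\qquad m(R)=\dim\NS(R)^0/V(R).
\]
If $R$ is projective and $g$ has a section, then $m(R)$ is the rank of the Mordell--Weil group of the Jacobian of the generic fibre, modulo its constant part. This is the Shioda--Tate formula~\cite{Sh}; it plays no role in the proofs.

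\begin{theorem}[rank formula]\label{thm:rank}
Let $p\colon S\to B$ and $g\colon R\to B$ be fibrations of compact K\"ahler surfaces over a smooth curve, with no common critical value. Suppose that $S$ is not projective and that $\chi(\cO_S)>0$. Then $X=S\times_BR$ is a smooth compact K\"ahler threefold, and
\[
  \delta(X)=\begin{cases} m(R)&\text{if $R$ is projective,}\\ m(R)+m(S)&\text{if $R$ is not projective.}\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor:main}
There is a simply connected compact K\"ahler threefold $X$ with
\[
  \dim\Hdg^4(X)=10\qquad\text{and}\qquad\dim\An^4(X)=2 .
\]
\end{corollary}

In the opposite direction we prove the following.

\begin{theorem}\label{thm:kappa}
If $X$ is a compact K\"ahler threefold with $\kappa(X)\le0$, then $\delta(X)=0$. This applies in particular when $a(X)=0$.
\end{theorem}

\subsection{The surfaces \texorpdfstring{$S_\eta$}{S(eta)}}
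Let $B$ be a compact curve of genus $\gamma\ge2$, and let $E=\C/\Z[\iu]$, with coordinate $z$. We identify $H^{0,1}(B)$ with the space of antiholomorphic $1$-forms. For $\eta\in H^{0,1}(B)$ let $S_\eta$ be the manifold $B\times E$ with the complex structure whose $(1,0)$-forms are spanned by those of $B$ and by $dz+\eta$. Locally $\eta=d\bar v$ with $v$ holomorphic, and then $z+\bar v$ is a holomorphic fibre coordinate. So $S_\eta$ is a holomorphic principal $E$-bundle over $B$. It is K\"ahler, with K\"ahler form $\omega_B+\iu\,(dz+\eta)\wedge(d\bar z+\bar\eta)$ for any K\"ahler form $\omega_B$ on $B$.

The class of the diagonal of a surface $S$ is the sum of its K\"unneth components
\[
  \Delta_{k,4-k}\in H^k(S)\otimes H^{4-k}(S),\qquad 0\le k\le4 ,
\]
and each of them lies in $\Hdg^4(S\times S)$.

\begin{theorem}[K\"unneth components]\label{thm:kunneth}
For $\eta$ outside a countable union of proper affine subspaces of $H^{0,1}(B)$, the classes $\Delta_{1,3}$ and $\Delta_{3,1}$ on $S_\eta\times S_\eta$ are not analytic.
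\end{theorem}

\section{Analytic classes}\label{sec:analytic}

Let $\varphi\colon Y\to X$ be a holomorphic map of compact complex manifolds. We use the formula $\varphi^*\ch(\cF)=\sum_i(-1)^i\ch(L_i\varphi^*\cF)$ and the Riemann--Roch theorem~\cite{Le}
\[
  \varphi_*\bigl(\ch(\cG)\td(Y)\bigr)=\ch(R\varphi_*\cG)\td(X).
\]
We also use the usual d\'evissage. A coherent sheaf on $X$ has a finite filtration whose quotients are sheaves on reduced irreducible subvarieties. For such a sheaf $\cG$ on $Z\subseteq X$, there is a projective desingularization $\varphi\colon Y\to Z$ such that $\cE=\varphi^*\cG/\text{torsion}$ is locally free (Rossi~\cite{Ro} and Hironaka). In the Grothendieck group, $\cG$ and $R\varphi_*\cE$ differ by sheaves with support of dimension less than $\dim Z$. Hence the classes $R\varphi_*\cE$ generate this group.

The next lemma is essentially contained in the introduction of~\cite{Vo}.

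\begin{lemma}\label{lem:functorial}
For a compact K\"ahler manifold $X$, the space $\An^*(X)$ is spanned by the Chern characters $\ch(\cF)$ of coherent sheaves, and it consists of Hodge classes. Analytic classes are preserved by pull-back and by Gysin maps.
\end{lemma}

\begin{proof}
Let $K(X)$ be the span of the $\ch(\cF)$. It is a ring, because $\ch(\cF)\ch(\cG)$ is the alternating sum of the Chern characters of the Tor sheaves, and it is preserved by pull-back. For a vector bundle $\cE$ the Adams operations show that $\sum_pk^p\ch_p(\cE)\in K(X)$ for all $k\ge1$. So each $\ch_p(\cE)$ lies in $K(X)$, and so do $\td(X)$ and its inverse. By Riemann--Roch, the spaces $K(X)$ are preserved by Gysin maps. Finally
\[
  \ch(R\varphi_*\cE)=\varphi_*\bigl(\ch(\cE)\td(Y)\,\varphi^*\td(X)^{-1}\bigr),
\]
and every homogeneous component of the right-hand side is a Hodge class in $\varphi_*K(Y)$. By d\'evissage, $K(X)$ is a graded algebra of Hodge classes. Hence it equals $\An^*(X)$.
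\end{proof}

On a threefold, analytic classes have only three sources. The induction below is the one used by Voisin~\cite[\S2 and Appendix]{Vo}.

\begin{proposition}\label{prop:sources}
Let $X$ be a compact K\"ahler threefold. Every element of $\An^4(X)$ is a rational combination of classes of the following kinds:
\begin{enumerate}[(a),leftmargin=0.9cm,itemsep=2pt]
\item products $\ell\cdot\ell'$ with $\ell,\ell'\in\NS(X)$;
\item classes $\iota_*\ell$, where $\iota\colon\widetilde Y\to X$ is a desingularization of an irreducible surface $Y\subset X$ and $\ell\in\NS(\widetilde Y)$;
\item classes $\beta\in\Hdg^4(X)$ with $\beta\cdot\omega\ge0$ for every K\"ahler class $\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:functorial} it suffices to treat $\ch_2(\cF)$. We use induction on the rank $r$ of $\cF$. If the support of $\cF$ has dimension at most $1$, then $\ch_2(\cF)$ is a combination of classes of curves, and these are of kind (c). For any torsion sheaf, d\'evissage and Riemann--Roch add only classes of kind (b). This settles $r=0$, and it allows us to assume that $\cF$ is reflexive.

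If $\cF$ has a subsheaf of rank strictly between $0$ and $r$, we apply the induction hypothesis to the subsheaf and to the quotient. Otherwise $\cF$ is stable with respect to every K\"ahler class $\omega$. By the theorem of Bando and Siu~\cite{BS}, a stable reflexive sheaf satisfies Bogomolov's inequality
\[
  \bigl(c_1(\cF)^2-2r\ch_2(\cF)\bigr)\cdot\omega\ge0 .
\]
So the class in parentheses is of kind (c), and $c_1(\cF)^2$ is of kind (a).
\end{proof}

\section{Proof of the rank formula}\label{sec:rank}

We begin with a standard fact.

\begin{lemma}\label{lem:degree}
Let $Y$ be a non-projective compact K\"ahler surface with a surjective map to a curve, and let $f$ be the class of a fibre. Then $\ell\cdot f=0$ for all $\ell\in\NS(Y)$.
\end{lemma}

\begin{proof}
Otherwise $(\ell+kf)^2=\ell^2+2k\,\ell\cdot f$ is positive for some $k\in\Z$. But a compact surface carrying a line bundle of positive square is projective~\cite[IV.6]{BHPV}.
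\end{proof}

Now take the data of Theorem~\ref{thm:rank}. By the lemma, $\NS(S)^0=\NS(S)$, and $K_S\cdot f=0$, so that $p$ is an elliptic fibration. Over each point of $B$ one of $p$ and $g$ is a submersion. Hence $X$ is a submanifold of $S\times R$; it is connected because the fibres of $p$ and $g$ are. Denote by $q_S$, $q_R$ and $h$ its projections to $S$, $R$ and $B$. For $x,x'\in H^2(S)$ and $y,y'\in H^2(R)$ we have
\begin{equation}\label{eq:push}
  q_{R*}(q_S^*x\cdot q_S^*x')=(x\cdot x')\,f,\qquad q_{R*}(q_S^*x\cdot q_R^*y)=(x\cdot f)\,y,\qquad q_{R*}(q_R^*y\cdot q_R^*y')=0 ,
\end{equation}
and the same with $S$ and $R$ exchanged. Fix $s\in H^2(S,\Q)$ with $s\cdot f=1$. It is not a Hodge class.

\subsection*{The Hodge classes}

\begin{lemma}\label{lem:H2}
The map $q_S^*+q_R^*\colon H^2(S)\oplus H^2(R)\to H^2(X)$ is surjective, and its kernel is spanned by $(f,-f)$.
\end{lemma}

\begin{proof}
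Put $\cM=R^1p_*\Q\otimes R^1g_*\Q$. We first show that $H^0(B,\cM)=0$. Let $B^\circ$ be the set of points that are regular values of both $p$ and $g$, and let $t\in B^\circ$.

Near a critical value $b$ of $p$ the sheaf $R^1g_*\Q$ is locally constant. The specialization map $H^1(S_b)\to H^1(S_t)$ is injective, because the image of the fundamental group of a nearby fibre has finite index in that of a tubular neighbourhood of $S_b$. The same holds with $p$ and $g$ exchanged. So a section of $\cM$ is determined by its value at $t$, which is a $\pi_1(B^\circ)$-invariant element of $H^1(S_t)\otimes H^1(R_t)$.

Let $N\subseteq\pi_1(B^\circ)$ be the normal subgroup generated by small loops around the critical values of $p$. It acts trivially on $H^1(R_t)$. Since $\chi(\cO_S)>0$, the relatively minimal model of $S$ has a fibre of positive Euler number, and the monodromy around it is not the identity~\cite[V.10 and V.12]{BHPV}. If the $j$-invariant of $p$ is constant, this monodromy has finite order in $\mathrm{SL}_2(\Z)$ and fixes no nonzero vector. If not, the monodromy group of $p$ has finite index in $\mathrm{SL}_2(\Z)$. Then $H^1(S_t)$ is an irreducible representation, and $H^1(S_t)^N$ is a proper subrepresentation. In both cases $H^1(S_t)^N=0$. Hence $H^0(B,\cM)=0$.

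By the K\"unneth formula on the fibres,
\[
  R^1h_*\Q=R^1p_*\Q\oplus R^1g_*\Q,\qquad R^2h_*\Q=R^2p_*\Q\oplus\cM\oplus R^2g_*\Q .
\]
So the terms $E_2^{0,2}$, $E_2^{1,1}$ and $E_2^{2,1}$ of the Leray spectral sequence of $h$ are the direct sums of the corresponding terms for $p$ and $g$. The only differentials are the $d_2\colon E_2^{0,k}\to E_2^{2,k-1}$, and they commute with pull-back. Therefore $E_\infty^{0,2}$ and $E_\infty^{1,1}$ are direct sums in the same way, while $E_\infty^{2,0}$ is spanned by $f$. This proves surjectivity.

Suppose that $q_S^*x+q_R^*y=0$. Multiply by $q_S^*s$ and apply $q_{R*}$. By~\eqref{eq:push} we get $y=-(x\cdot s)f$. Likewise $x$ is a multiple of $f$. Since $q_S^*f=q_R^*f\ne0$, the kernel is as stated.
\end{proof}

\begin{proposition}\label{prop:hodge}
We have $\NS(X)=q_S^*\NS(S)+q_R^*\NS(R)$, and $\alpha\mapsto(q_{S*}\alpha,q_{R*}\alpha)$ is an isomorphism
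\begin{equation}\label{eq:iso}
  \Hdg^4(X)\cong\NS(S)\oplus\NS(R)^0 .
\end{equation}
The class that corresponds to $(0,y)$ is $q_S^*s\cdot q_R^*y$.
\end{proposition}

\begin{proof}
The kernel in Lemma~\ref{lem:H2} has type $(1,1)$. So if $q_S^*x+q_R^*y$ has type $(1,1)$, then $x$ and $y$ have no component of type $(2,0)$ or $(0,2)$. This gives $\NS(X)$.

By Poincar\'e duality, $(q_{S*},q_{R*})$ is the transpose of the map of Lemma~\ref{lem:H2}. It is thus injective on $H^4(X)$, and its image consists of the pairs $(x,y)$ with $x\cdot f=y\cdot f$. It shifts Hodge types by $(-1,-1)$. Hence $\alpha$ is a Hodge class if and only if $x$ and $y$ are, and then $x\cdot f=0$ by Lemma~\ref{lem:degree}. This gives~\eqref{eq:iso}. The last assertion follows from~\eqref{eq:push}.
\end{proof}

\subsection*{The analytic classes}

\begin{proposition}\label{prop:vertical}
If $\alpha\in\An^4(X)$, then $q_{R*}\alpha\in V(R)$. If $R$ is not projective, then also $q_{S*}\alpha\in V(S)$.
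\end{proposition}

\begin{proof}
We go through the three kinds of classes in Proposition~\ref{prop:sources}.

(a) By Proposition~\ref{prop:hodge} and~\eqref{eq:push}, and because $x\cdot f=0$ for $x\in\NS(S)$, the class $q_{R*}(\ell\cdot\ell')$ is a multiple of $f$.

(b) Every class in $\NS(X)$ has degree zero on the fibres of $q_R$. This applies to $[Y]$, so $q_R(Y)\ne R$. If $q_R(Y)$ is a point, then $q_{R*}\iota_*\ell=0$. If it is a curve $\Gamma$, then $q_{R*}\iota_*\ell=d\,[\Gamma]$, where $d$ is the degree of $\ell$ on a general fibre of $\widetilde Y\to\Gamma$. We are done if $\Gamma$ lies in a fibre of $g$. If it does not, then $Y$ contains the curve $S_{g(r)}\times\{r\}$ for general $r\in\Gamma$, so $\widetilde Y$ maps onto $S$. Hence $\widetilde Y$ is not projective, and $d=0$ by Lemma~\ref{lem:degree}.

(c) Put $y=q_{R*}\beta$. By Proposition~\ref{prop:hodge}, $y\cdot f=0$. For a K\"ahler class $\omega$ on $R$, the class $q_R^*\omega$ is a limit of K\"ahler classes on $X$, so $y\cdot\omega=\beta\cdot q_R^*\omega\ge0$. On a compact K\"ahler surface the dual of the nef cone is the pseudoeffective cone, and every pseudoeffective class is the sum of a nef class and the class of an effective real divisor~\cite[\S4]{Bou}. Write $y=P+[D]$ accordingly. Since $f$ is nef and $y\cdot f=0$, we have $P\cdot f=D\cdot f=0$. So $D$ is supported in fibres. Since $P^2\ge0$ and $f^2=0$, the Hodge index theorem shows that $P$ is a multiple of $f$. Thus $y\in V(R)\otimes\R$, and $y$ is rational.

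The argument used only Proposition~\ref{prop:hodge} and the fact that $S$ is not projective. If $R$ is not projective, then $\NS(R)^0=\NS(R)$, and it applies equally with $S$ and $R$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We use the identification~\eqref{eq:iso}. Let $\Gamma$ be a component of a fibre $R_b$, and choose a point of $S_b$. Their product is a curve in $X$ of class $(0,[\Gamma])$. The same construction applies to $S$, so $\An^4(X)$ contains $V(S)\oplus V(R)$. If $R$ is not projective, equality holds by Proposition~\ref{prop:vertical}.

Let $R$ be projective, with an ample class $H$. For $x\in\NS(S)$ the analytic class $q_S^*x\cdot q_R^*H$ corresponds to $((H\cdot f)\,x,0)$, and $H\cdot f>0$. With Proposition~\ref{prop:vertical} we obtain
\begin{equation}\label{eq:an}
  \An^4(X)\cong\NS(S)\oplus V(R).
\end{equation}
In both cases the formula for $\delta(X)$ follows.
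\end{proof}

\subsection*{A simply connected example}
In the K3 lattice $U^3\oplus E_8(-1)^2$ take a primitive isotropic vector $e$ in the first copy of $U$. By the surjectivity of the period map~\cite[VIII.14]{BHPV}, a very general period orthogonal to $e$ gives a K3 surface $S$ with Picard group $\Z e$. It is not projective. By Riemann--Roch, $e$ or $-e$ has two independent sections, so $a(S)=1$. The algebraic reduction of $S$ is an elliptic fibration $p\colon S\to\PP^1$~\cite[VI.5]{BHPV}. We have $\NS(S)=\Q f$ and $\chi(\cO_S)=2$.

For $d\ge3$ let $R_d$ be the blow-up of $\PP^2$ at the $d^2$ base points of a general pencil of curves of degree $d$. All fibres of $g\colon R_d\to\PP^1$ are irreducible, and the exceptional curves are disjoint sections. Hence $V(R_d)=\Q f$ and $\dim\NS(R_d)^0=d^2$. After composing $g$ with a general automorphism of $\PP^1$, we may form
\[
  X_d=S\times_{\PP^1}R_d .
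\]

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By~\eqref{eq:iso} and~\eqref{eq:an}, $\dim\Hdg^4(X_d)=d^2+1$ and $\dim\An^4(X_d)=2$. We show that $X_d$ is simply connected; the case $d=3$ is then the corollary.

A section $\sigma$ of $g$ gives a section of $q_S$. Over a dense Zariski open subset of $S$, the map $q_S$ is a fibre bundle with fibre $R_t=g^{-1}(t)$. So $\pi_1(X_d)$ is generated by the image of $\pi_1(R_t)$ and by loops in the section. The latter are trivial, since $S$ is simply connected.

Choose a closed disc $D\subset\PP^1$ that contains no critical value of $p$, and whose interior contains $t$ and all critical values of $g$. The kernel of $\pi_1(g^{-1}(D))\to\pi_1(R_d)=1$ is normally generated by the loop $\sigma(\partial D)$, which bounds $\sigma(D)$. Thus $g^{-1}(D)$ is simply connected. A $C^\infty$ section of $p$ over $D$ lifts $g^{-1}(D)$ to $X_d$, and this lift contains a fibre $R_t$ of $q_S$. Hence the image of $\pi_1(R_t)$ is trivial too.
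\end{proof}

\section{Threefolds of Kodaira dimension at most zero}\label{sec:kappa}

\begin{lemma}\label{lem:descent}
Let $X'\dashrightarrow X$ be a dominant meromorphic map of compact K\"ahler threefolds. If $\delta(X')=0$, then $\delta(X)=0$.
\end{lemma}

\begin{proof}
Blowing up a point or a smooth connected curve adds to $H^4$ the class of a line in the exceptional divisor, and this class is analytic. So the condition $\delta=0$ passes to such blow-ups. By Hironaka's theorem we may assume that the map is a holomorphic map $\varphi$. For $\alpha\in\Hdg^4(X)$ the class $\varphi^*\alpha$ is analytic, and so is $\varphi_*\varphi^*\alpha=(\deg\varphi)\,\alpha$.
\end{proof}

\begin{lemma}\label{lem:tori}
On a complex torus $T$ of dimension $n$, every Hodge class of degree $2n-2$ is analytic.
\end{lemma}

\begin{proof}
Regard a nonzero Hodge class $\alpha$ as an element of $H_2(T)=\bigwedge^2H_1(T)$. It defines a morphism of Hodge structures $H^1(T)\to H_1(T)$, up to a Tate twist. The image is $H_1(T')$ for a subtorus $T'$, of dimension $k$ say, and $\alpha$ is a nondegenerate element of $\bigwedge^2H_1(T')$. Its inverse is a class $\lambda\in\NS(T')$. In a symplectic basis one sees that $\lambda^{k-1}$ is Poincar\'e dual, on $T'$, to a nonzero multiple of $\alpha$. So $\alpha$ is the Gysin image of an analytic class.
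\end{proof}

\begin{lemma}\label{lem:conic}
Let $\pi\colon X\to S$ be a fibration of a compact K\"ahler threefold over a compact K\"ahler surface, with general fibre $\PP^1$. Then $\delta(X)=0$.
\end{lemma}

\begin{proof}
For $x\in H^2(S)$ we have $\pi_*(K_X\cdot\pi^*x)=-2x$. So $H^2(X)=\pi^*H^2(S)\oplus M$ as Hodge structures, where $M$ is the kernel of $\ell\mapsto\pi_*(K_X\cdot\ell)$. Every holomorphic $2$-form on $X$ comes from $S$, so $M\subseteq\NS(X)$.

Let $A$ be the space of analytic classes in the kernel of $\pi_*\colon H^4(X)\to H^2(S)$. It contains the classes of all curves contracted by $\pi$. For $\alpha\in\Hdg^4(X)$, the class $\alpha+\frac12K_X\cdot\pi^*\pi_*\alpha$ lies in $\ker\pi_*$ and differs from $\alpha$ by an analytic class. It therefore suffices to show that $A=\ker\pi_*$. By duality, we must show that a class $\ell\in H^2(X)$ orthogonal to $A$ lies in $\pi^*H^2(S)$. We may assume that $\ell\in M$, and that $\ell=c_1(L)$ for a line bundle $L$.

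The bundle $L$ is trivial on the general fibre. So $(\pi_*L)^{**}$ is a line bundle on $S$, and its pull-back is meromorphically isomorphic to $L$. Hence $\ell=\pi^*x+[D]$, with $x\in\NS(S)$ and a divisor $D$ that does not dominate $S$. The class $[D]$ is again orthogonal to $A$. Let $\Gamma$ be a curve in the image of $D$. The preimage of a small general disc transversal to $\Gamma$ is a smooth surface, and $D$ has degree zero on each component of its central fibre. By Zariski's lemma~\cite[III.8]{BHPV}, $D$ restricts on this surface to a rational multiple of the central fibre. We subtract this multiple of $\pi^*\Gamma$ from $D$, for each $\Gamma$. We may thus assume that $D$ is a $\Q$-divisor with finite image in $S$.

Now $[D]\cdot\pi^*H^2(S)=0$. It follows that $\mu\cdot[D]\in A$ for all $\mu\in M$, so that $\mu\cdot[D]^2=0$. Hence $\omega\cdot[D]^2=0$ for a K\"ahler class $\omega$ on $X$. The form $(u,v)\mapsto\omega\cdot u\cdot v$ on $H^{1,1}(X,\R)$ has signature $(1,h^{1,1}-1)$. The pull-back of a K\"ahler class of $S$ has positive square and is orthogonal to $[D]$. Therefore $[D]=0$.
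\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
A projective threefold has defect zero, by the hard Lefschetz theorem. We may thus assume that $X$ is not projective. Then $H^{2,0}(X)\ne0$ by Kodaira's criterion.

If $\kappa(X)=-\infty$, then $X$ is uniruled~\cite[Cor.~1.4]{HP}. Since $H^{2,0}(X)\ne0$, the base of its maximal rationally connected fibration is a surface. So Lemma~\ref{lem:conic} applies to a modification of $X$, and Lemma~\ref{lem:descent} gives $\delta(X)=0$.

Let $\kappa(X)=0$. Minimal models exist for K\"ahler threefolds~\cite{HP}, and abundance holds for them (\cite{CHP}, completed in~\cite{DO,GP}). So $X$ is bimeromorphic to a terminal compact K\"ahler threefold with torsion canonical class. By the decomposition theorem~\cite[Thm.~A]{BGL}, this threefold has a finite cover that is a product of a torus, irreducible Calabi--Yau varieties and irreducible symplectic varieties. An irreducible Calabi--Yau threefold has no nonzero holomorphic $2$-form, so it does not occur. Hence $X$ is dominated by a torus, or by the product $C\times S$ of an elliptic curve and a K3 surface. A torus has defect zero by Lemma~\ref{lem:tori}. So does the product, since $\Hdg^4(C\times S)=H^4(S)\oplus\bigl(H^2(C)\otimes\NS(S)\bigr)$. Lemma~\ref{lem:descent} concludes the proof. The last assertion holds because $\kappa(X)\le a(X)$.
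\end{proof}

\section{The diagonal of a surface}\label{sec:diagonal}

We now prove Theorem~\ref{thm:kunneth}. We shall write down a linear form on $H^4(S_\eta\times S_\eta)$ that vanishes on all analytic classes, but not on $\Delta_{1,3}$ or $\Delta_{3,1}$.

\subsection*{The choice of \texorpdfstring{$\eta$}{eta}}
Put $Z=B\times B\times E\times E$, with coordinates $\zeta_1,\zeta_2$ on the last two factors. Consider the countably many linear maps from $H^{0,1}(B)$ to $H^{0,1}(Z)$ or $H^{0,2}(Z)$ given by
\[
  \lambda_{a,b}(\eta)=a\pr_1^*\eta+b\pr_2^*\eta\quad\bigl(a,b\in\Q(\iu)\bigr),\qquad
  \lambda_0(\eta)=d\bar\zeta_1\wedge\pr_1^*\eta+d\bar\zeta_2\wedge\pr_2^*\eta .
\]

\begin{lemma}\label{lem:general}
Every $\eta$ outside a countable union of proper affine subspaces has the following property. Let $\lambda$ be one of these maps, with values in $H^{0,k}(Z)$, and let $G\colon Y\to Z$ be a holomorphic map from a projective manifold. If $G^*\lambda(\eta)$ is the $(0,k)$-component of a class in $H^k(Y,\Q(\iu))$, then $G^*\circ\lambda=0$.
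\end{lemma}

\begin{proof}
The Hodge structure $H^k(Y,\Q)$ is polarizable, so the image of $G^*$ is a direct summand. Projecting onto it, we find $v\in H^k(Z,\Q(\iu))$ with $G^*\lambda(\eta)=(G^*v)^{0,k}$. Thus
\[
  \lambda(\eta)\in v^{0,k}+K^{0,k},\qquad K=\ker G^*\subseteq H^k(Z,\Q).
\]
There are only countably many triples $(\lambda,v,K)$, with $K$ a rational Hodge substructure of $H^k(Z,\Q)$. For each of them this condition on $\eta$ defines an affine subspace, possibly empty. It is a proper one unless the image of $\lambda$ lies in $K^{0,k}$. We remove all the proper ones.
\end{proof}

Fix such an $\eta$, and put $S=S_\eta$.

\subsection*{Line bundles after base change}
Let $Y$ be a projective manifold and $u=(u_1,u_2)\colon Y\to B\times B$ a holomorphic map. Let $\pi\colon W_Y\to Y$ be the pull-back of the bundle $S\times S\to B\times B$. As a real manifold, $W_Y=Y\times E\times E$. Its $(1,0)$-forms are spanned by those of $Y$ and by the closed forms
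\[
  w_j=dz_j+u_j^*\eta\qquad(j=1,2).
\]
It is a compact K\"ahler manifold. Its cohomology is $H^*(Y,\C)\otimes\bigwedge(w_1,w_2,\bar w_1,\bar w_2)$, with the evident Hodge types. We call $Y$ a \emph{dominant surface} if $\dim Y=2$ and $u$ is surjective.

A class $\ell\in\NS(W_Y)$ has type $(1,1)$ on the fibres of $\pi$. So it can be written
\begin{equation}\label{eq:ell}
  \ell=b+\sum_j\bigl(\xi_j\wedge dz_j+\bar\xi_j\wedge d\bar z_j\bigr)+\iu\sum_{j,k}h_{jk}\,dz_j\wedge d\bar z_k ,
\end{equation}
with $b\in H^2(Y,\Q)$, $\xi_j\in H^1(Y,\Q(\iu))$, and a Hermitian matrix $(h_{jk})$ with entries in $\Q(\iu)$.

\begin{lemma}\label{lem:line}
Let $\ell\in\NS(W_Y)$ be written as in~\eqref{eq:ell}.
\begin{enumerate}[(i),leftmargin=0.9cm,itemsep=2pt]
\item For $k=1,2$, the map $h_{1k}u_1^*+h_{2k}u_2^*$ vanishes on $H^{0,1}(B)$.
\item If $Y$ is a dominant surface, then all $h_{jk}$ vanish and each $\bar\xi_j$ is the class of a holomorphic form. This form satisfies $\bar\xi_j\wedge u_j^*\omega=0$ for every holomorphic $1$-form $\omega$ on $B$.
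\end{enumerate}
\end{lemma}

\begin{proof}
The projection onto the classes of type $(0,*)$ is a ring homomorphism. It sends $dz_j$ to $-u_j^*\eta$ and $d\bar z_j$ to $\bar w_j$. The equation $\ell^{0,2}=0$ therefore reads
\begin{equation}\label{eq:type}
  (\bar\xi_k)^{0,1}=\iu\sum_jh_{jk}\,u_j^*\eta\quad(k=1,2),\qquad b^{0,2}=\sum_j\xi_j^{0,1}\wedge u_j^*\eta .
\end{equation}
Part (i) follows from the first equation and Lemma~\ref{lem:general}, with $G=(u,0,0)$.

Let $Y$ be a dominant surface. The pull-backs of a nonzero form by $u_1$ and $u_2$ are linearly independent, so $h_{jk}=0$ by (i). By~\eqref{eq:type}, $\bar\xi_j$ is a holomorphic form, and its periods lie in $\Q(\iu)$. After multiplying $\ell$ by a positive integer we have $\bar\xi_j=\varphi_j^*dz$ for holomorphic maps $\varphi_j\colon Y\to E$. The second equation of~\eqref{eq:type} becomes $b^{0,2}=G^*\lambda_0(\eta)$, with $G=(u,\varphi_1,\varphi_2)$. We apply Lemma~\ref{lem:general} and conjugate. This gives
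\[
  \bar\xi_1\wedge u_1^*\omega+\bar\xi_2\wedge u_2^*\omega=0\qquad\text{for all }\omega\in H^{1,0}(B),
\]
an identity of holomorphic forms. Since $\gamma\ge2$, the canonical map of $B$ is a nonconstant morphism. So at a general point $y\in Y$ there is a form $\omega$ with $u_2^*\omega=0$ and $u_1^*\omega\ne0$ at $y$. Hence $\bar\xi_1$ is proportional to $du_1$ at $y$. The same argument applies to $\bar\xi_2$.
\end{proof}

\begin{lemma}\label{lem:fibres}
Let $Y$ be a dominant surface. Every Hodge class of degree $2$ or $4$ on $W_Y$ restricts to zero on the fibres of $\pi$. No proper analytic subset of $W_Y$ maps onto $Y$.
\end{lemma}

\begin{proof}
In degree $2$ this is Lemma~\ref{lem:line}(ii). Next apply Lemma~\ref{lem:line}(i) to the curve $B$, with $u_1$ the identity and $u_2$ constant, and to a class pulled back from the first factor $S$. It gives $h_{11}=0$. So all classes in $\NS(S)$ have degree zero on the fibres of $S\to B$.

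Now let $x\in\Hdg^4(W_Y)$, and let $r\colon W_Y\to S$ be the first projection. The class $r_*(x\cdot u_2^*[\mathrm{pt}])$ lies in $\NS(S)$. Its degree on a fibre of $S$ is $\deg u$ times the degree of $x$ on a fibre of $\pi$. So the latter is zero.

A proper irreducible subvariety mapping onto $Y$ would have codimension $1$ or $2$. It would cut out a nonzero effective cycle on a general fibre, and such a cycle has a nonzero class.
\end{proof}

\subsection*{The linear form}
Let $\theta\in H^1(B)\otimes H^1(B)$ be the middle K\"unneth component of the diagonal of $B$. Let $s_j\in H^2(W_Y)$ be the pull-back of the class of a point from the $j$-th factor $E$ of the real manifold $Y\times E\times E$. Define
\[
  \Phi_Y(x)=\int_{W_Y}x\cdot u^*\theta\cdot(s_1-s_2),\qquad x\in H^*(W_Y).
\]
Only the component of $x$ of degree $2\dim Y$ contributes. A map $\nu\colon Y'\to Y$ over $B\times B$ induces $\tilde\nu\colon W_{Y'}\to W_Y$, and $\Phi_Y\circ\tilde\nu_*=\Phi_{Y'}$ by the projection formula. If $Y$ is a point, then $\Phi_Y=0$.

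\begin{proposition}\label{prop:phi}
Let $Y$ be a curve or a dominant surface. Then $\Phi_Y(\ch\cF)=0$ for every coherent sheaf $\cF$ on $W_Y$.
\end{proposition}

\begin{proof}
\emph{Step 1: curves.} Write $\ell=c_1(\cF)$ as in~\eqref{eq:ell}. Then $\Phi_Y(\ch\cF)=\Phi_Y(\ell)$ is a constant times $(h_{22}-h_{11})\int_Yu^*\theta$. The integral vanishes if $u_1$ or $u_2$ is constant. So assume that neither is, and that $(h_{jk})\ne0$. Both maps $u_j^*$ are injective, so Lemma~\ref{lem:line}(i) gives $u_1^*=c\,u_2^*$ on $H^{0,1}(B)$, for some $c\ne0$. Then $u_1$ and $u_2$ have the same composite with the canonical map of $B$, so $\deg u_1=\deg u_2$. Integrating $\omega\wedge\bar\omega$ gives $\deg u_1=|c|^2\deg u_2$. Hence $|c|=1$. By Lemma~\ref{lem:line}(i) again, $h_{2k}=-c\,h_{1k}$ for $k=1,2$. Therefore
\[
  h_{22}=-c\,h_{12}=-c\,\overline{h_{21}}=|c|^2h_{11}=h_{11}.
\]

In the remaining steps $Y$ is a dominant surface. We use induction on the rank of $\cF$, for all such $Y$ at once.

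\smallskip\noindent\emph{Step 2: torsion sheaves.} By Lemma~\ref{lem:fibres}, the support of a torsion sheaf lies over a proper subvariety of $Y$. Its class in the Grothendieck group is thus a combination of classes $\tilde\nu_*\cG$. Here $\nu\colon Y'\to Y$ is the normalization of an irreducible curve or the inclusion of a point, and $\cG$ is coherent on $W_{Y'}$. The relative tangent bundle of $\pi$ is trivial. So Riemann--Roch gives $\ch(\tilde\nu_*\cG)=\tilde\nu_*(\ch(\cG)\cdot t)$, where $t\in1+H^2(Y')$. The pull-back of $\theta$ to $Y'$ is annihilated by $H^2(Y')$. Hence $\Phi_Y(\ch\tilde\nu_*\cG)=\Phi_{Y'}(\ch\cG)$, and this is zero by Step~1.

\smallskip\noindent\emph{Step 3: rank one.} By Step~2 we may assume that $\cF$ is a line bundle, with class $\ell$ as in~\eqref{eq:ell}. By Lemma~\ref{lem:line}(ii) we have $h_{jk}=0$. The only terms of $\ell^2$ that contribute to $\Phi_Y$ are then the multiples of $\xi_j\wedge\bar\xi_j\wedge dz_j\wedge d\bar z_j$. So $\Phi_Y(\ell^2)$ is a combination of the two integrals $\int_Y\xi_j\wedge\bar\xi_j\wedge u^*\theta$. The class $u^*\theta$ is a sum of products, each of which has a factor $u_j^*\omega$ or $u_j^*\bar\omega$ with $\omega$ holomorphic. Both integrals vanish by Lemma~\ref{lem:line}(ii).

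\smallskip\noindent\emph{Step 4: in higher rank the general fibre is not simple.} Let $\cF$ have rank $r\ge2$. We may assume that it is torsion-free. By Lemma~\ref{lem:fibres}, its restriction $\cF_y$ to a general fibre $A=E\times E$ is a vector bundle with $c_1=c_2=0$. So $\chi(\cEnd\,\cF_y)=0$. Suppose that $h^0(\cEnd\,\cF_y)=1$. By Serre duality, $h^1(\cEnd\,\cF_y)=2$.

A theorem of Mukai~\cite[Thm.~5.8]{Mu} says that a simple bundle $\cE$ on an abelian variety $A$ with $h^1(\cEnd\,\cE)=\dim A$ is the direct image $\psi_*L$ of a line bundle under an isogeny $\psi\colon A'\to A$. We apply it to $\cF_y$. Since $\psi^*\cF_y$ is a sum of translates of $L$, we get $c_1(L)=0$. So $L=\psi^*L'$ for some $L'\in\mathrm{Pic}^0(A)$. Then $\cF_y=L'\otimes\psi_*\cO_{A'}$ is a sum of $r$ line bundles, which contradicts simplicity. Hence $h^0(\cEnd\,\cF_y)\ge2$.

\smallskip\noindent\emph{Step 5: splitting by base change.} By Step~4 and generic base change, the coherent sheaf $\pi_*\cEnd\,\cF$ has rank at least $2$. Since $Y$ is projective, there are an ample line bundle $H$ on $Y$ and a morphism $e\colon\cF\to\cF\otimes\pi^*H$ that is not a scalar on the general fibre. The coefficients of its characteristic polynomial are sections of the bundles $\pi^*H^{k}$. They are defined where $\cF$ is locally free, they extend by Hartogs' theorem, and they come from $Y$. The characteristic equation thus defines a surface in the total space of $H$ that is finite over $Y$. Let $\nu\colon Y'\to Y$ be a desingularization of one of its irreducible components. Then $Y'$ is a dominant surface, and it carries a tautological eigenvalue $\tau\in H^0(Y',\nu^*H)$.

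Put $\cF'=\tilde\nu^*\cF/\text{torsion}$. The morphism $e-\tau$ on $\cF'$ is nonzero and has determinant zero. So its kernel and its image have rank less than $r$, and $\Phi_{Y'}(\ch\cF')=0$ by induction. The difference between $\ch\cF'$ and $\tilde\nu^*\ch\cF$ is a combination of Chern characters of torsion sheaves. By Step~2,
\[
  (\deg\nu)\,\Phi_Y(\ch\cF)=\Phi_{Y'}(\tilde\nu^*\ch\cF)=\Phi_{Y'}(\ch\cF')=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kunneth}]
Take $Y=B\times B$, so that $W_Y=S\times S$. By Proposition~\ref{prop:phi} and Lemma~\ref{lem:functorial}, $\Phi_Y$ vanishes on $\An^4(S\times S)$. The class $\theta\cdot s_1$ lies in $H^3(S)\otimes H^1(S)$, and $\theta\cdot s_2$ lies in $H^1(S)\otimes H^3(S)$. Write $\Delta_S$ and $\Delta_B$ for the diagonals of $S$ and $B$. Then
\[
  \Phi_Y(\Delta_{1,3})=\int_{\Delta_S}\theta\cdot s_1=\int_{\Delta_B}\theta=-2\gamma\ne0 .
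\]
In the same way $\Phi_Y(\Delta_{3,1})=2\gamma\ne0$.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{All dimensions and degrees}
We can now list the cases in which the K\"ahler form of the Hodge conjecture is true.

\begin{corollary}\label{cor:list}
Let $0\le p\le n$. The equality $\An^{2p}(X)=\Hdg^{2p}(X)$ holds for all compact K\"ahler manifolds of dimension $n$ if and only if $p\in\{0,1,n\}$. In all other cases there is a simply connected counterexample.
\end{corollary}

\begin{proof}
The cases $p=0,1,n$ are clear. Let $2\le p\le n-1$, and let $\alpha$ be a non-analytic Hodge class of degree $4$ on $X_3$. On $X_3\times\PP^{n-3}$ consider $\alpha\cdot H^{p-2}$, where $H$ is the hyperplane class. If it were analytic, then so would be its product with $H^{n-1-p}$, and also the Gysin image of this product in $X_3$. But this image is $\alpha$.
\end{proof}

\begin{corollary}
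In every dimension $n\ge2$ there is a compact K\"ahler manifold whose diagonal has a non-analytic K\"unneth component.
\end{corollary}

\begin{proof}
Take $X=S_\eta\times\PP^{n-2}$ and the component in $H^{2n-1}(X)\otimes H^1(X)$. Restrict it to $S_\eta\times\{\mathrm{pt}\}$ in the second factor, and push it forward to $S_\eta$ in the first. The result is $\Delta_{3,1}$.
\end{proof}

\subsection{Classes supported on a surface}
The next corollary answers the question of Lin~\cite[\S1.4]{Lin}. Two components suffice, and by Lin's result one does not.

\begin{corollary}\label{cor:lin}
The threefold $X_3$ contains a smooth surface $Y$, the disjoint union of two K3 surfaces, and carries a Hodge class of degree $4$ that vanishes on $X_3\setminus Y$ but is not the Gysin image of a Hodge class on $Y$.
\end{corollary}

\begin{proof}
Let $D_1,D_2\subset R_3$ be two exceptional curves. They are disjoint sections, so the surfaces $Y_i=q_R^{-1}(D_i)$ are disjoint copies of $S$. Put $Y=Y_1\cup Y_2$ and $y=[D_1]-[D_2]\in\NS(R_3)^0$. By Proposition~\ref{prop:hodge},
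\[
  \alpha=q_S^*s\cdot\bigl([Y_1]-[Y_2]\bigr)
\]
is a Hodge class with $q_{R*}\alpha=y$. It vanishes outside $Y$. Since $y^2=-2$, we have $y\notin\Q f=V(R_3)$. So $\alpha$ is not analytic, by Proposition~\ref{prop:vertical}. On the other hand, the Gysin image of a Hodge class on $Y$ is analytic.
\end{proof}

\subsection{Algebraic dimension and Kodaira dimension}

\begin{corollary}\label{cor:invariants}
A compact K\"ahler threefold with $\delta(X)>0$ and with given invariants $a(X)=a$ and $\kappa(X)=\kappa$ exists if and only if $(a,\kappa)$ is one of $(1,1)$, $(2,1)$ and $(2,2)$.
\end{corollary}

\begin{proof}
If $\delta(X)>0$, then $X$ is not projective, so $a\le2$ by Moishezon's theorem. Moreover $1\le\kappa\le a$ by Theorem~\ref{thm:kappa}. The three pairs are realized in Examples~\ref{ex:pencils} and~\ref{ex:K3}.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

\begin{example}[pencils of plane curves]\label{ex:pencils}
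The threefold $X_d$ of Section~\ref{sec:rank} has defect $d^2-1$. So the defect of simply connected threefolds is unbounded. Since $X_d$ maps onto $R_d$ and onto $S$, we have $a(X_d)=2$. Let $H$ be the pull-back to $R_d$ of the class of a line. By adjunction,
\[
  K_{X_d}=q_R^*(K_{R_d}+2f)=q_R^*\bigl((d-3)H+f\bigr).
\]
Hence $\kappa(X_3)=1$, and $\kappa(X_d)=2$ for $d\ge4$.
\end{example}

\begin{example}[two K3 surfaces]\label{ex:K3}
Keep $S$ and $e$ as in Section~\ref{sec:rank}, and choose $v\in E_8(-1)$ with $v^2=-4$. A very general period orthogonal to $e$ and $v$ gives a non-projective K3 surface $R$ with Picard group $\Z e\oplus\Z v$. As before, it is elliptic over $\PP^1$. It has no class of square $-2$, so all fibres are irreducible and $m(R)=1$. After a general automorphism of $\PP^1$ we may form $X=S\times_{\PP^1}R$, and $\delta(X)=1$. We have $K_X=2f$, so $\kappa(X)=1$. By Proposition~\ref{prop:hodge}, every divisor class is zero on the general fibre of $X\to\PP^1$. So all divisors lie in fibres, and $a(X)=1$.
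\end{example}

\begin{example}[a surface times a curve]
Let $B$ be any compact curve. Choose a finite map $B\to\PP^1$ that is unramified over the critical values of the K3 fibration $S\to\PP^1$, and put $S'=S\times_{\PP^1}B$. This is a non-projective K\"ahler surface with $\chi(\cO_{S'})>0$. For a second compact curve $C$ take $R=B\times C$. Then $S'\times_BR=S'\times C$, and Theorem~\ref{thm:rank} gives
\[
  \delta(S'\times C)=\operatorname{rank}\Hom\bigl(\mathrm{Jac}(B),\mathrm{Jac}(C)\bigr).
\]
For $C=B$ of positive genus this is not zero. So the K\"ahler form of the Hodge conjecture can fail on the product of a surface and an elliptic curve.
\end{example}

\begin{remark}[scope]
Nothing here bears on the Hodge conjecture for projective manifolds. If $S$ is projective, then $s$ can be taken proportional to the class of a multisection, and $q_S^*s\cdot q_R^*y$ is algebraic. In Kodaira dimension $1$ and $2$ we have computed the defect only for the fibre products of Theorem~\ref{thm:rank}. We do not give a formula that is valid for all such threefolds.
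\end{remark}

\end{document}
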